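\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\F{{\mathbf F}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\RR{\mathfrak{R}}
\def\O{{\mathfrak O}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\Hom{\mathrm{Hom}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\ord{\mathrm{ord}}
\def\an{\mathrm{an}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Direct factors of products of hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a principally polarized abelian variety of dimension $g\ge 3$
over a number field. Suppose that its $2$-division field has Galois group
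$\Sp_{2g}(\F_2)$. Suppose also that $A$ has either a semistable reduction of
toric rank at least $3$, or a good reduction in characteristic $2$ of $2$-rank
at least $3$. We prove that no complex abelian variety isogenous to $A$ is a
direct factor of a product of hyperelliptic Jacobians, whatever their genera.
Such $A$ exist over $\Q$ for all $g\ge 3$, and there is an explicit one with $g=3$.
\end{abstract}

\maketitle

\section{Notation and statements}

Throughout, $K$ is a field of characteristic zero and $\Omega$ is an arbitrary
algebraically closed field containing $K$. The case to keep in mind is
$K=\Q$, $\Omega=\C$. We denote by $\Gal(K)$ the absolute Galois group of $K$;
each of its elements extends to an automorphism of $\Omega$. Varieties and
morphisms are over $\Omega$ unless a smaller field is named.

For an abelian variety $X$, let $X^t$ be its dual, $X_n$ the group of its
points killed by $n$, and $T(X)$ its $2$-adic Tate module. Put
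$$H(X)=\Hom(T(X),\Z_2).$$
An element of $H(X)$ reduces modulo $2$ to a linear form on $X_2$. We fix a
generator of $\Z_2(1)$, so that the Weil pairing identifies $H(X^t)$ with $T(X)$.

By a {\sl hyperelliptic curve} we mean a smooth projective connected double
cover $C$ of $\P^1$ of positive genus; genus one is allowed. Its Jacobian is
denoted by $J(C)$.

Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g$
over $K$, with theta divisor $\Theta$. The Galois group of $K(A_2)/K$ is a
subgroup of $\Sp(A_2)\cong\Sp_{2g}(\F_2)$. We are concerned with the case in
which it is the whole group.

\begin{thm}[Main Theorem]
\label{main}
Suppose that $g\ge 3$ and $\Gal(K(A_2)/K)=\Sp(A_2)$. Suppose that $K$ has a
discrete valuation $v$ with one of the following properties:
\begin{enumerate}
\item[(a)] $A$ has semistable reduction at $v$, of toric rank at least $3$;
\item[(b)] $v$ has residue characteristic $2$, and $A$ has good reduction at
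$v$, of $2$-rank at least $3$.
\end{enumerate}
Let $X$ and $Y$ be abelian varieties isogenous to $A$ over $\Omega$. If a
homomorphism $u:X\to Y$ factors through a product of hyperelliptic Jacobians,
then
$$\dim_{\F_2}u(X_2)\le 4.$$
\end{thm}

Nothing is assumed about the genera, the fields of definition or the
reductions of the hyperelliptic curves.

\begin{cor}
\label{factor}
Let $A$ be as in Theorem \ref{main}, and let $X$ be isogenous to $A$ over $\Omega$.
\begin{enumerate}
\item[(i)] $X$ is not a direct factor of a product of hyperelliptic Jacobians.
More generally, no $X\times X'$ is the image of such a product under an isogeny
of odd degree.
\item[(ii)] If $X$ is an abelian subvariety of a hyperelliptic Jacobian, then
the kernel of the polarization induced on $X$ contains $(\Z/2\Z)^{2g-4}$.
\item[(iii)] If $C$ is hyperelliptic and $\phi:C\to A$ is a morphism, then
$2g$ divides $\deg\phi^*\Theta$. Every rational curve on the Kummer variety
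$A/\pm1$, embedded by $|2\Theta|$, has degree divisible by $2g$.
\end{enumerate}
\end{cor}

\begin{thm}
\label{exist}
For each $g\ge 3$ there are infinitely many $g$-dimensional principally
polarized abelian varieties over $\Q$ that satisfy the hypotheses of
Theorem \ref{main} and are pairwise non-isogenous over $\C$. One of them is
the Jacobian of the plane quartic of Example \ref{quartic}.
\end{thm}

If $A$ is only a quotient of a hyperelliptic Jacobian, then that Jacobian is
isogenous to some product $A\times B$. The next statement, which needs no
valuation, restricts the complement $B$.

\begin{thm}
\label{disjoint}
Suppose that $g\ge 3$ and $\Gal(K(A_2)/K)=\Sp(A_2)$. Let $B$ be an abelian
variety over $K$, possibly zero. Let $M$ be the field generated over $K$ by
all torsion points of $B$ and all points of odd order on $A$. If $K(A_2)$ and
$M$ are linearly disjoint over $K$, then $A\times B$ is not isogenous over
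$\Omega$ to a hyperelliptic Jacobian.
\end{thm}

\begin{rem}
Pirola \cite{Pirola} proved that a very general complex abelian variety of
dimension at least $3$ is not a quotient of a hyperelliptic Jacobian; see also
\cite{OJ}. By Engel, de Gaay Fortman and Schreieder \cite{EGFS}, a very
general principally polarized abelian variety of dimension at least $4$ is not
a direct factor of a product of Jacobians; for the link with the integral
Hodge conjecture see \cite{BG,Voisin}. Both theorems discard countably many
subvarieties of the moduli space, so neither gives an example over
$\overline{\Q}$.

Over $\overline{\Q}$ there are abelian varieties isogenous to no Jacobian
\cite{CO,Ts1,MZ}. For $g\ge4$ there are $g$-dimensional ones that are not
quotients of Jacobians of dimension at most $2g-1$ \cite{Ts2}. In these results
the genus is bounded. The same is true of \cite{Kon}, which exhibits isogeny
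classes over $p$-adic fields that contain no hyperelliptic Jacobian.
\end{rem}

\begin{rem}
Two questions over $\overline{\Q}$ remain open, and we do not settle them:
whether every abelian variety is a {\sl quotient} of a hyperelliptic Jacobian,
and whether every abelian variety is a direct factor of a product of
{\sl arbitrary} Jacobians. What we settle is the problem common to the two,
that of direct factors of products of hyperelliptic Jacobians. We know of no
earlier counterexample to it over $\overline{\Q}$. The bound $g\ge3$ in
Corollary \ref{factor} is sharp, since a principally polarized abelian
surface is a product of hyperelliptic Jacobians.
\end{rem}

\begin{rem}
The idea of combining a constraint on cohomology modulo a prime at one place
with a large global Galois action goes back to Bloch and Esnault \cite{BE};
see also \cite{Schoen,Totaro}. Diaz \cite{Diaz} applied their results to Kummer
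varieties. Our argument does not use those results. The technique of excluding
homomorphisms by means of the permutation action on Weierstrass points and
linearly disjoint division fields is due to Zarhin \cite{Zarhin}, who compares
two hyperelliptic Jacobians over a common field.
\end{rem}

Section \ref{statements} states the two facts about valuations on which the
argument rests. Theorem \ref{main} and Corollary \ref{factor} are deduced from
them in \S\ref{proofm}. Theorems \ref{disjoint} and \ref{exist} are proved in
\S\ref{division} and \S\ref{examples}. The auxiliary statements are proved in
Sections \ref{linear} and \ref{proofs}.

\section{Weierstrass points and valuations: statements}
\label{statements}

Let $C$ be a hyperelliptic curve, $\iota$ its involution, and $\RR$ the set of
fixed points of $\iota$, which we call the Weierstrass points. The following
description of $J(C)_2$ is classical \cite[Ch. IIIa]{Mumford}.

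Let $Q_{\RR}$ be the $\F_2$-vector space of subsets of $\RR$ of even
cardinality, each subset being identified with its complement. Addition is the
symmetric difference. Fix $P_0\in\RR$. The map
$$S\mapsto \sum_{P\in S}(P-P_0)$$
is an isomorphism $Q_{\RR}\cong J(C)_2$ that does not depend on $P_0$. Under
it the Weil pairing becomes
$$\langle S,S'\rangle=\#(S\cap S')\bmod 2.$$
For $D\in J(C)_2$, the function $P\mapsto\langle D,P-P_0\rangle$ on $\RR$ is
the indicator function of that representative of $D$ which omits $P_0$.
Therefore
\begin{equation}
\label{weil}
\langle D,D'\rangle=\sum_{P\in\RR}\langle D,P-P_0\rangle\,\langle D',P-P_0\rangle
\qquad (D,D'\in J(C)_2).
\end{equation}

In the rest of this section $A$ and $v$ are as in Theorem \ref{main}. Let
$\nu$ be a real-valued valuation of $\Omega$ that extends $v$; such extensions
exist. The completion $\Omega_\nu$ is algebraically closed. We write $\O$ for
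its valuation ring and $k$ for its residue field.

Let $W$ be an abelian variety isogenous to a power of $A$. We attach to it a
commutative group $\Sigma_\nu(W)$ and a homomorphism
$$\tau_\nu:W(\Omega_\nu)\to\Sigma_\nu(W).$$

In case (a) we use the Raynaud uniformization $W^{\an}=G^{\an}/\Lambda$ over
$\Omega_\nu$; see \cite{BL2} and \cite[\S 6.5]{Berkovich}. Here $G$ is an
extension of an abelian variety with good reduction by a torus of some
dimension $t$. The valuation map $G^{\an}\to\R^t$ sends $\Lambda$ isomorphically
onto a lattice. We put $\Sigma_\nu(W)=\R^t/\Lambda$ and let $\tau_\nu$ be the
induced map. It is defined and continuous on the whole Berkovich space
$W^{\an}$, and it commutes with $-1$.

In case (b) the variety $W$ extends to an abelian scheme $\mathcal W$ over
$\O$. We put $\Sigma_\nu(W)=\mathcal W(k)$, let $\tau_\nu$ be the reduction map,
and let $t$ be the $2$-rank of the special fibre.

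In both cases the construction is functorial in $W$. The $2$-primary torsion
of $\Sigma_\nu(W)$ is isomorphic to $(\Q_2/\Z_2)^t$, and $\tau_\nu$ maps
$T(W)$ onto its Tate module $\Z_2^t$.

\begin{defn}
$E_\nu(W)\subset H(W)$ is the module of those linear forms on $T(W)$ that
factor through $\tau_\nu$.
\end{defn}

\begin{rem}
\label{E}
We shall use the following properties.
\begin{enumerate}
\item[(i)] $E_\nu(W)$ is a direct summand of $H(W)$ of rank $t$. If
$y\in E_\nu(W)$, then the linear form $y \bmod 2$ on $W_2$ factors through
$\tau_\nu$.
\item[(ii)] Let $\alpha:A\to Y$ be an isogeny and $y\in H(Y)$. If
$\alpha^*y\in E_\nu(A)\otimes\Q_2$, then $y\in E_\nu(Y)$. Indeed, choose
$\beta:Y\to A$ such that $\alpha\beta$ is a nonzero integer $n$. By
functoriality $ny=\beta^*\alpha^*y$ lies in $E_\nu(Y)\otimes\Q_2$, and (i) applies.
\item[(iii)] Let $\psi(y,z)=y(\lambda^{-1}z)$ be the symplectic form that
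$\lambda$ defines on $V:=H(A)\otimes\Q_2$. Then $E_\nu(A)$ is isotropic.
Indeed, $\lambda^{-1}E_\nu(A)$ is the Tate module of the torus in case (a), by
Grothendieck's orthogonality theorem \cite{SGA}. In case (b) it is the Tate
module of the multiplicative part of the $2$-divisible group, by Cartier
duality. In either case it is killed by $\tau_\nu$.
\end{enumerate}
\end{rem}

The first of the following two statements is global, and the second is local.
Both are proved in \S\ref{proofs}.

\begin{lem}
\label{places}
Every isotropic subspace of $V$ of dimension at most $3$ is contained in
$E_\nu(A)\otimes\Q_2$ for a suitable extension $\nu$ of $v$.
\end{lem}

\begin{thm}
\label{parity}
Let $W$ be isogenous to a power of $A$. Let $C$ be a hyperelliptic curve and
$\phi:C\to W$ a morphism with $\phi\circ\iota=-\phi$. Then for every $\nu$,
all fibres of the map
$$\tau_\nu\circ\phi:\RR\to\Sigma_\nu(W)$$
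have even cardinality.
\end{thm}

\section{Proof of Main Theorem}
\label{proofm}

Write $u=\sum_{i=1}^r b_ia_i$, where
$$a_i:X\to J(C_i),\qquad b_i:J(C_i)\to Y$$
are homomorphisms and the curves $C_i$ are hyperelliptic. Let $\RR_i$ be the
set of Weierstrass points of $C_i$, and fix $P_i\in\RR_i$. Put $Z=X^t$. We
identify $J(C_i)$ with its dual, so that $a_i^t$ maps $J(C_i)$ to $Z$. The
morphism
$$\phi_i:C_i\to Y\times Z,\qquad P\mapsto\bigl(b_i(P-P_i),\,a_i^t(P-P_i)\bigr)$$
satisfies $\phi_i\circ\iota=-\phi_i$.

Let $\RR$ now denote the disjoint union of the $\RR_i$. To $y\in H(Y)$ and
$z\in H(Z)$ we attach functions $\tilde y,\tilde z:\RR\to\F_2$ by the rule
$$\tilde y(P)=y\bigl(b_i(P-P_i)\bigr),\qquad
\tilde z(P)=z\bigl(a_i^t(P-P_i)\bigr)\qquad (P\in\RR_i).$$
This makes sense because $P-P_i\in J(C_i)_2$. The functions $\tilde y$ and
$\tilde z$ depend additively on $y$ and $z$.

Since $H(Z)=T(X)$, there is a bilinear pairing
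$$\beta:H(Y)\times H(Z)\to\Z_2,\qquad \beta(y,z)=y(uz).$$
Its rank modulo $2$ is $\dim_{\F_2}u(X_2)$. Assume that this rank is at least
$5$. We shall reach a contradiction in three steps.

{\bf Step 1.} We claim that
\begin{equation}
\label{second}
\sum_{P\in\RR}\tilde y(P)\tilde z(P)=\beta(y,z)\bmod 2 .
\end{equation}
Let $\bar z\in X_2$ be the reduction of $z$. Let $D_i\in J(C_i)_2$ be the point
such that $y(b_iD)=\langle D_i,D\rangle$ for all $D\in J(C_i)_2$. For
$P\in\RR_i$ we have
$$\tilde y(P)=\langle D_i,P-P_i\rangle,\qquad
\tilde z(P)=\langle a_i\bar z,P-P_i\rangle .$$
By \eqref{weil}, the sum over $\RR_i$ equals
$\langle D_i,a_i\bar z\rangle=y(b_ia_i\bar z)$. Summing over $i$ gives
\eqref{second}.

{\bf Step 2.} Choose isogenies $\alpha:A\to Y$ and $\gamma:A\to Z$. By means of
$\alpha^*$ and $\gamma^*$ we regard $H(Y)$ and $H(Z)$ as lattices in $V$. By
Lemma \ref{image}, $\End(A)=\Z$. Hence $u$ is a rational multiple of the
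isogeny $\alpha\lambda^{-1}\gamma^t:X\to Y$, and the multiple is nonzero. This
means that
\begin{equation}
\label{prop}
\beta(y,z)=c\,\psi(y,z)\qquad\text{for a constant } c\ne0 .
\end{equation}

Call a triple $(y,y',z)\in H(Y)\times H(Y)\times H(Z)$ {\sl isotropic} if
$$\psi(y,y')=\beta(y,z)=\beta(y',z)=0.$$
We claim that every isotropic triple satisfies
\begin{equation}
\label{third}
\sum_{P\in\RR}\tilde y(P)\tilde y'(P)\tilde z(P)=0 .
\end{equation}
By \eqref{prop}, the vectors $y,y',z$ span an isotropic subspace of $V$. By
Lemma \ref{places} and Remark \ref{E}(ii), there is a $\nu$ with
$y,y'\in E_\nu(Y)$ and $z\in E_\nu(Z)$. By Remark \ref{E}(i), the functions
$\tilde y,\tilde y',\tilde z$ are constant on each fibre of
$$\tau_\nu\circ\phi_i:\RR_i\to\Sigma_\nu(Y\times Z).$$
These fibres have even cardinality by Theorem \ref{parity}, and \eqref{third}
follows. Note that $\nu$ depends on the triple, while the set $\RR$ and the
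functions on it do not depend on $\nu$.

{\bf Step 3.} Since $\beta$ has rank at least $5$ modulo $2$, Lemma \ref{dual}
provides $y_1,y_2,y_3\in H(Y)$ and $z_1,z_2,z_3\in H(Z)$ with
$$\psi(y_j,y_l)=0,\qquad \beta(y_j,z_l)=\delta_{jl}.$$
The following seven triples are then isotropic:
\begin{gather*}
(y_2,y_3,z_1),\qquad (y_1,y_3,z_2),\qquad (y_1,y_2,z_3),\\
(y_1-y_2,\,y_3,\,z_1+z_2),\quad (y_1-y_3,\,y_2,\,z_1+z_3),\quad
(y_2-y_3,\,y_1,\,z_2+z_3),\\
(y_1-y_2,\,y_1-y_3,\,z_1+z_2+z_3).
\end{gather*}
Add the seven corresponding equalities \eqref{third}, and apply Lemma
\ref{seven} at each point of $\RR$. The result is
$$\sum_{P\in\RR}\tilde y_1(P)\bigl(\tilde z_1(P)+\tilde z_2(P)+\tilde z_3(P)\bigr)=0.$$
But by \eqref{second} the left-hand side equals $\beta(y_1,z_1+z_2+z_3)=1$
modulo $2$. This contradiction proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{factor}]
(i) Let $J$ be a product of hyperelliptic Jacobians, and let $J\to X\times X'$
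be an isogeny of odd degree $N$. Multiplication by $N$ on $X\times X'$, and
hence on $X$, factors through $J$. It is bijective on $X_2$, which has
dimension $2g\ge6$. This contradicts Theorem \ref{main}.

(ii) The induced polarization is the composition $X\to J(C)\to X^t$, and $X^t$
is isogenous to $A$. By Theorem \ref{main}, its kernel on $X_2$ has dimension
at least $2g-4$.

(iii) Let $b:J(C)\to A$ be induced by $\phi$. The endomorphism $bb^t\lambda$ of
$A$ is an integer $m$, by Lemma \ref{image}. It factors through $J(C)$, so $m$
is even by Theorem \ref{main}. The homology class of $\phi_*C$ in
$\bigwedge^2T(A)$ is the image under $b$ of the bivector dual to the Weil
pairing of $J(C)$. It is therefore $m$ times the bivector dual to the Weil
pairing of $(A,\lambda)$. The latter pairs with the class of $\Theta$ to $g$.
Hence $\deg\phi^*\Theta=mg$.

Now take a rational curve of degree $d$ on $A/\pm1$. Its preimage in $A$ is
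irreducible, because $A$ contains no rational curves. The normalization of the
preimage is a hyperelliptic curve $\phi:C\to A$, and $2d=\deg\phi^*(2\Theta)$.
\end{proof}

\section{Linearly disjoint division fields}
\label{division}

\begin{proof}[Proof of Theorem \ref{disjoint}]
By linear disjointness, $\Gal(M(A_2)/M)=\Sp(A_2)$. By Lemma \ref{image}, the
image of $\Gal(M)$ in $\Aut(T(A))$ contains $\Sp(T(A))$. On the other hand,
$\Gal(M)$ fixes all torsion points of $B$. It also fixes those of $B^t$, which
is isogenous to $B$ over $K$. Every homomorphism $A\to B^t$ is defined over a
finite extension of $M$, and open subgroups of $\Sp(T(A))$ act irreducibly on
$T(A)\otimes\Q_2$. Hence $\Hom(A,B^t)=0$.

Suppose that $\pi:A\times B\to J=J(C)$ is an isogeny, with $C$ hyperelliptic.
The genus of $C$ is at least $3$, so $\#\RR\ge8$. The pull-back of the
principal polarization of $J$ has the form
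$$\mu=n\lambda\times\mu_B,$$
where $n$ is a positive integer and $\mu_B$ is a polarization of $B$. It is
defined over $M$, because $\mu_B$ is determined by its effect on torsion points.

Use $\pi$ to regard $T(J)$ as a lattice in $(T(A)\oplus T(B))\otimes\Q_2$; it
contains $T(A)\oplus T(B)$. Let $e$ and $e_A$ be the unimodular Weil pairings on
$T(J)$ and $T(A)$. Then $T(A)$ and $T(B)$ are $e$-orthogonal, and $e=ne_A$ on
$T(A)$.

Let $\sigma\in\Aut(\Omega/M)$ preserve the lattice $T(J)$. We claim that
$\sigma$ acts on $T(J)/2T(J)=Q_{\RR}$ through a permutation of $\RR$. Indeed,
$\sigma$ preserves the $2$-primary part of $\ker\pi$, which is
$T(J)/(T(A)\oplus T(B))$. It fixes the odd part of $\ker\pi$, and it fixes
$\mu$. Hence there is an isomorphism of principally polarized abelian varieties
$\kappa:{}^\sigma\! J\to J$ with $\kappa\circ{}^\sigma\pi=\pi$. The action of
$\sigma$ on $T(J)/2T(J)=J_2$ is $D\mapsto\kappa(\sigma D)$. By the Torelli
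theorem \cite[Theorem 12.1]{Milne}, $\pm\kappa$ is induced by an isomorphism
${}^\sigma C\to C$. That isomorphism respects Weierstrass points, which proves
the claim.

It remains to produce many such $\sigma$. The module
$$L=T(J)\cap(T(A)\otimes\Q_2)$$
is a direct summand of $T(J)$. Choose a basis $t_1,\dots,t_{2g}$ of $T(A)$ and
integers $n_j\ge0$ such that the $l_j=2^{-n_j}t_j$ form a basis of $L$. Let
$2^d$ be the exact power of $2$ that divides $n$. We have
$$e(l_j,l_{j'})=n\,2^{-n_j-n_{j'}}e_A(t_j,t_{j'})\in\Z_2 .$$
It follows that the $t_j$ with $2n_j>d$ span an isotropic subspace of $A_2$.
There are thus at most $g$ such indices $j$. The $l_j$ with $2n_j\le d$
therefore span a direct summand $N$ of $T(J)$ of rank at least $g$.

For $l\in N$ consider the symplectic transvection
$$\sigma_l(x)=x+e(x,l)\,l .$$
It preserves $T(J)$ and fixes $T(B)$ pointwise. We may write $l=2^{-h}t$ with
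$t\in T(A)$ and $2h\le d$. For $x\in T(A)$ we then have
$$\sigma_l(x)=x+n\,2^{-2h}e_A(x,t)\,t\in T(A).$$
So $\sigma_l$ lies in $\Sp(T(A))\times\{1\}$, and it is induced by an element
of $\Aut(\Omega/M)$. By the claim, the transvection of $Q_{\RR}$ along any
vector of $N/2N$ comes from a permutation of $\RR$. Since
$\dim_{\F_2} N/2N\ge g\ge3$, this contradicts Lemma \ref{transv}.
\end{proof}

\section{Examples}
\label{examples}

\begin{ex}
\label{quartic}
Let $A$ be the Jacobian of the plane quartic
$$x^3y-x^2y^2+x^2z^2+xy^3-xyz^2-xz^3-y^4+y^3z-y^2z^2-yz^3=0$$
over $\Q$. Zywina \cite{Zywina} proved that $\Gal(\Q)$ acts on the torsion of
$A$ through the full group $\GSp_6(\widehat{\Z})$, and that the curve has good
reduction at $2$.

Let $c_m$ be the coefficient of the monomial with exponent vector $m$. In
characteristic $2$ the Cartier operator has the matrix $(c_{2m-m'})$, where
$m$ and $m'$ run through $(2,1,1)$, $(1,2,1)$, $(1,1,2)$ \cite{SV}. Here this
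matrix is
$$\begin{pmatrix}0&0&1\\1&0&1\\1&1&1\end{pmatrix},$$
which is invertible over $\F_2$. So the reduction has $2$-rank $3$, and
Theorem \ref{main} applies with condition (b). Theorem \ref{disjoint} applies
as well, with $B=0$.
\end{ex}

\begin{proof}[Proof of Theorem \ref{exist}]
We use trigonal curves, as is done in \cite{LSTX2} to obtain large Galois
images. If $g$ is even, let $S=\P^1\times\P^1$ and let $\mathcal L$ have
bidegree $(3,g/2+1)$. If $g$ is odd, let $S$ be the blow-up of $\P^2$ at a
rational point, and let $\mathcal L=3H+\frac{g-1}{2}F$. Here $H$ is the
pull-back of a line and $F$ is the class of the ruling.

In both cases $\mathcal L$ is ample, and the smooth members of $|\mathcal L|$
have genus $g$. The adjoint class is $(1,g/2-1)$ or $H+\frac{g-3}{2}F$. It is
indivisible, and its sections map $S$ onto a surface. For an ample line bundle
on a smooth toric surface whose adjoint has these two properties, Cr\'etois and
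Lang \cite[Theorem 1]{CL} proved that the monodromy of the family of smooth
members is the full mapping class group.

In particular, the monodromy on points of order $2$ is $\Sp_{2g}(\F_2)$. By
Hilbert's irreducibility theorem, the Jacobian $A$ of every member of
$|\mathcal L|(\Q)$ outside a thin set satisfies $\Gal(\Q(A_2)/\Q)=\Sp(A_2)$.

Let $p$ be a sufficiently large prime. We choose a nodal member $D_0$ of
$|\mathcal L|$ over $\F_p$ as follows. If $g$ is even, $D_0$ consists of $3$
lines of one ruling and $g/2+1$ lines of the other. It has $g/2+4$ components
and $3g/2+3$ nodes. If $g$ is odd, $D_0$ consists of $3$ curves of class $H$
and $(g-1)/2$ curves of class $F$, in general position. It has $(g+5)/2$
components and $(3g+3)/2$ nodes.

In both cases the dual graph of $D_0$ has first Betti number $g$. So if a smooth
member over $\Q$ reduces to $D_0$, then its Jacobian has semistable reduction
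at $p$ of toric rank $g$ \cite[\S\S 9.2, 9.4]{BLR}.

The integral equations that reduce to a given equation of $D_0$ have positive
density, while those that lie in a thin set have density zero
\cite[Ch. 13]{Serre}. Hence some member satisfies both requirements, and its
Jacobian satisfies Theorem \ref{main} with condition (a) at $p$.

Finally, the set of primes at which the reduction is not potentially good is
finite and depends only on the geometric isogeny class. Letting $p$ grow, we
obtain infinitely many isogeny classes.
\end{proof}

\section{Linear algebra}
\label{linear}

We collect here the group theory and linear algebra that were used above.

\begin{lem}
\label{image}
Suppose that $g\ge3$ and $\Gal(K(A_2)/K)=\Sp(A_2)$. Then the image of
$\Gal(K)$ in $\Aut(T(A))$ contains $\Sp(T(A))$, and the ring $\End(A)$ of all
$\Omega$-endomorphisms of $A$ is $\Z$.
\end{lem}

\begin{proof}
The image is a closed subgroup of $\GSp(T(A))$. The closure of its commutator
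subgroup lies in $\Sp(T(A))$. It maps onto $\Sp_{2g}(\F_2)$, since that group
is perfect for $g\ge3$. By \cite{LSTX1}, for $g\ge2$ and every prime $\ell$
(including $2$), no proper closed subgroup of $\Sp_{2g}(\Z_\ell)$ maps onto
$\Sp_{2g}(\F_\ell)$. This gives the first assertion.

An endomorphism of $A$ is defined over a finite extension of $K$. It therefore
commutes with an open subgroup of $\Sp(T(A))$, and so it acts on $T(A)$ as a
scalar. Since $\End(A)\otimes\Z_2$ embeds in $\End(T(A))$, we get $\End(A)=\Z$.
\end{proof}

\begin{lem}
\label{dual}
Let $H$ and $H'$ be free $\Z_2$-modules of finite rank. Let $\psi$ be an
alternating form on $H\otimes\Q_2$, and let $\beta:H\times H'\to\Z_2$ be a
bilinear pairing of rank at least $5$ modulo $2$. Then there are
$y_1,y_2,y_3\in H$ and $z_1,z_2,z_3\in H'$ such that $\psi(y_j,y_l)=0$ and
$\beta(y_j,z_l)=\delta_{jl}$ for all $j,l$.
\end{lem}

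\begin{proof}
Choose a direct summand $H_0\subset H$ of rank $5$ such that $\beta$ embeds
$H_0/2H_0$ in $\Hom(H',\F_2)$. An alternating form on a $5$-dimensional space
has an isotropic subspace of dimension $3$. Take such a subspace of
$H_0\otimes\Q_2$. Its intersection with $H_0$ is a direct summand of $H_0$; let
$y_1,y_2,y_3$ be a basis of it. The three forms $\beta(y_j,\cdot)$ are linearly
independent modulo $2$. So the map $H'\to\Z_2^3$ that they define is
surjective, and we take for $z_1,z_2,z_3$ preimages of the standard basis.
\end{proof}

\begin{lem}
\label{seven}
For all $y_1,y_2,y_3,z_1,z_2,z_3\in\F_2$,
\begin{align*}
y_1(z_1+z_2+z_3)={}&y_2y_3z_1+y_1y_3z_2+y_1y_2z_3\\
&+(y_1+y_2)y_3(z_1+z_2)+(y_1+y_3)y_2(z_1+z_3)\\
&+(y_2+y_3)y_1(z_2+z_3)+(y_1+y_2)(y_1+y_3)(z_1+z_2+z_3).
\end{align*}
\end{lem}

\begin{proof}
Put $s=y_1y_2+y_1y_3+y_2y_3$. In the sum of the first six terms on the right,
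the coefficient of $z_1$ is
$$y_2y_3+(y_1+y_2)y_3+(y_1+y_3)y_2=s.$$
By symmetry the coefficients of $z_2$ and $z_3$ are also $s$. Since
$y_1^2=y_1$, the last term equals $(y_1+s)(z_1+z_2+z_3)$.
\end{proof}

\begin{lem}
\label{transv}
Let $\RR$ be a set of even cardinality at least $8$, and let $U$ be a subspace
of $Q_{\RR}$. Suppose that for every $S\in U$ the transvection
$x\mapsto x+\langle x,S\rangle S$ is induced by a permutation of $\RR$. Then
$\dim_{\F_2} U\le2$.
\end{lem}

\begin{proof}
Call an element of $Q_{\RR}$ a {\sl pair} if it is represented by a
two-element set. Let $S$ represent a nonzero element of $U$, and choose
$P\in S$ and $P'\notin S$. The transvection along $S$ sends $\{P,P'\}$ to
$S+\{P,P'\}$, a set of the same cardinality as $S$. Permutations send pairs to
pairs, so $S$ is a pair.

Since $\#\RR\ge8$, the sum of two disjoint pairs is not a pair. Thus any two
nonzero elements of $U$ are pairs that meet. A plane in $U$ therefore consists
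of zero and the three sides of a triangle. No fourth pair meets all three sides.
\end{proof}

\section{Weierstrass points and valuations: proofs}
\label{proofs}

\begin{proof}[Proof of Lemma \ref{places}]
Fix one extension $\nu$ of $v$. If $\sigma\in\Aut(\Omega/K)$, then
$\nu\circ\sigma^{-1}$ is another extension. Since $A$ is defined over $K$,
transport of structure gives
$$E_{\nu\circ\sigma^{-1}}(A)=\sigma E_\nu(A).$$
By Lemma \ref{image}, the collection of all the modules $E_\nu(A)$ is stable
under $\Sp(H(A))$. By Remark \ref{E}, each of them is an isotropic direct
summand of $H(A)$ of rank at least $3$.

A basis of an isotropic direct summand extends to a symplectic basis of
$H(A)$. So $\Sp(H(A))$ is transitive on the isotropic direct summands of any
given rank. It remains to apply this to the intersection of $H(A)$ with the
given subspace of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
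We work over $\Omega_\nu$ and write $\Sigma$ and $\tau$ for $\Sigma_\nu(W)$ and
$\tau_\nu$. The map $\tau\phi$ sends $\RR$ to the finite group $\Sigma_2$ of
elements killed by $2$. Fix $s\in\Sigma_2$.

{\bf Step 1. A model.} We choose a semistable model $\mathcal C$ of $C$ over
$\O$ to which $\iota$ extends. In case (a) we take the stable model of the
marked curve $(C,\RR)$; the points of $\RR$ then reduce to smooth points.

In case (b) we require instead that $\phi$ extend to a morphism
$\mathcal C\to\mathcal W$. For this, take the closure of the graph of $\phi$ in
the product of the stable marked model and $\mathcal W$. It is stable under
$(\iota,-1)$. Let $\mathcal C$ be the unique minimal semistable model that
dominates it \cite{Temkin}. By uniqueness, $\iota$ extends to $\mathcal C$.

Let $\mathcal C_k$ be the special fibre. Each irreducible component $D$ of
$\mathcal C_k$ corresponds to a point $\xi_D\in C^{\an}$. The points of
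$C^{\an}$ that reduce to a given closed point form an open disc if that point
is smooth, and an open annulus if it is a node \cite{BL1}.

{\bf Step 2. A closed subset of the special fibre.} In case (a), let $F$ be the
union of the components $D$ with $\tau\phi(\xi_D)=s$. In case (b), let $F$ be
the preimage of $s$ under $\mathcal C_k\to\mathcal W_k$. Since $s=-s$, the
closed set $F\subset\mathcal C_k$ is $\iota$-stable.

A {\sl branch} is a pair $(D,b)$, where $D$ is a component of $\mathcal C_k$
and $b$ is a closed point of the normalization of $D$. It is a
{\sl boundary branch} if $b$ lies over $F$ and $D\not\subset F$. There are
finitely many boundary branches, and $\iota$ permutes them. We claim:
\begin{enumerate}
\item[(1)] a point $P\in\RR$ reduces into $F$ if and only if $\tau\phi(P)=s$;
\item[(2)] if $\iota$ fixes a boundary branch $(D,b)$, then $k$ has
characteristic $2$ and $\iota$ acts nontrivially on $D$.
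\end{enumerate}

In case (b), assertion (1) is the definition of $F$. As for (2), the component
$D$ meets $F$ without lying in it, so its image in $\mathcal W_k$ is a curve.
If $\iota$ were trivial on $D$, then this curve would be fixed pointwise by
$-1$. That is impossible, because $\Sigma_2$ is finite.

In case (a) we use the following observation. Let $I\subset C^{\an}$ be an
$\iota$-stable arc whose ends are fixed by $\iota$. An involution of an interval
that fixes both ends is the identity. Hence the continuous map $\tau\phi$ sends
$I$ into the finite set $\Sigma_2$, and so it is constant on $I$.

Let $P\in\RR$. It reduces to a smooth point of a component $D$, and $\iota$
fixes this point and preserves $D$. The residue disc, together with $\xi_D$,
contains a unique arc from $P$ to $\xi_D$. The observation gives
$\tau\phi(P)=\tau\phi(\xi_D)$, which proves (1).

A boundary branch $(D,b)$ lies over a node that joins $D$ to a component
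$D'\subset F$. If $\iota$ fixes the branch, then it fixes the node and preserves
$D$ and $D'$. The residue annulus, together with $\xi_D$ and $\xi_{D'}$, contains
a unique arc joining these two points. The observation gives
$\tau\phi(\xi_D)=\tau\phi(\xi_{D'})=s$, contrary to $D\not\subset F$. So in case
(a) no boundary branch is fixed, and (2) holds.

{\bf Step 3. Counting zeros and poles.} Write $C$ as $w^2=f(x)$, where $f$ has
even degree and no multiple roots. The function $w$ has simple zeros at the
points of $\RR$. Its poles are two points that are interchanged by $\iota$, and
they have the same order. Put
$$\delta=\sum_{P}\ord_P(w),$$
where $P$ runs through the points of $C(\Omega_\nu)$ that reduce into $F$. Since
$F$ is $\iota$-stable, the poles make an even contribution to $\delta$. By (1),
it suffices to show that $\delta$ is even.

For each component $D$, divide $w$ by a constant of absolute value
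$|w(\xi_D)|$ and reduce. This gives a nonzero rational function $w_D$ on $D$,
well defined up to a factor in $k^*$. For every closed point $q$ of
$\mathcal C_k$ one has
$$\sum_{P\text{ reducing to }q}\ord_P(w)=\sum_{(D,b)\text{ over }q}\ord_b(w_D);$$
see \cite[\S 3]{BL1}. Sum this over $q\in F$. A component contained in $F$
contributes the degree of a principal divisor, which is zero. Therefore
$$\delta=\sum_{(D,b)\text{ boundary}}\ord_b(w_D).$$

Since $\iota^*w=-w$, two branches that are interchanged by $\iota$ contribute
equally. Let $(D,b)$ be a fixed boundary branch. By (2), the characteristic of
$k$ is $2$, so $\iota^*w_D=-w_D=w_D$. Again by (2), the extension
$k(D)/k(D)^{\iota}$ has degree $2$. It is ramified at the fixed point $b$. Since
$w_D$ lies in $k(D)^\iota$, the number $\ord_b(w_D)$ is even. Hence $\delta$ is
even.
\end{proof}

\end{document}
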